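\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\epsilon}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\question}[1]{\begin{center}\fbox{\parbox{0.9\textwidth}{\centering #1}}\end{center}}

\title{A Universal Sketch for Spanners and Graph Properties\\ in Dynamic Multigraph Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
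Single pass algorithms and lower bounds for dynamic graph streams have mostly been found one problem at a time. We determine the space complexity of two general classes of problems at once, in streams of polynomial length where parallel edges are allowed. The first class contains every isomorphism invariant property or parameter of the connected components of the input. The second contains every problem that asks for a subgraph spanning all input edges, under any monotone, isomorphism invariant and componentwise notion of spanning. Examples are spanners, fault tolerant spanners and connectivity certificates.

To each such problem we attach a combinatorial parameter $\kappa$. Roughly, it is the connectivity above which new edges inside a bipartite subgraph stop mattering. We show that $\wt O(n\kappa)$ bits suffice, and that every algorithm needs $n^{1-\eps}\kappa$ bits for every $\eps>0$. The upper bound is attained by one linear sketch, built from a random rigidity matrix, that depends on the problem only through $\kappa$. This sketch is therefore \emph{universal}: whatever problem in these classes some algorithm solves in space $S$, the sketch solves in space $S\cdot n^{o(1)}$. In particular, we characterize the componentwise graph properties that can be decided in $n^{1+o(1)}$ space.
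\end{abstract}

\section{Introduction}
Ahn, Guha and McGregor \cite{AGM12} showed that $\wt O(n)$ linear measurements of a multigraph suffice to find a spanning forest. Sketches for spectral sparsifiers \cite{KLMMS14}, vertex connectivity \cite{GMT15,AS23} and other problems followed. Filtser, Kapralov and Nouri \cite{FKN21} gave the first nontrivial single pass sketch for spanners, by running a known sketch on random induced subgraphs. They asked for the best tradeoffs that any linear sketch can achieve.

The difficulty in such a question is not specific to distances. Spanners are easy in insertion-only streams, so a lower bound has to exclude every way of exploiting linearity, including ways that nobody has thought of. Algorithms for dynamic streams are essentially linear sketches \cite{LNW14,HLY19,JLY26}, but this equivalence does not say which sketches are useful. We study the underlying question directly:

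\question{Which graph problems can be solved in one pass over a dynamic stream, and in how much space? Is there a single sketch that is optimal for all of them?}

\paragraph{The model.} A \emph{dynamic stream} inserts and deletes copies of edges on the vertex set $[n]$. Only a copy that is present can be deleted, and a pair may carry several copies, as in \cite{AGM12}. The input graph $G$ consists of the pairs that carry at least one copy at the end. Streams have polynomial length. Algorithms are randomized, make one pass, and succeed with probability $2/3$. Space is the number of bits kept between updates.

\paragraph{Solid graphs.} The answer involves a mixture of vertex and edge connectivity. A \emph{$k$-separation} of a graph is a partition $(A,Z,B)$ of its vertices such that $A,B\neq\emptyset$, $|Z|\le k$, and the edges between $A$ and $B$ form a graph with at most $k^2$ edges and maximum degree at most $k$. A graph with at least two vertices is \emph{$k$-solid} if it has no $k$-separation. A $k$-solid graph is $(k+1)$-connected, and a $(k^2+k+1)$-connected graph is $k$-solid.

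One \emph{round of $k$-completion} takes every $k$-solid bipartite subgraph of $G$, not necessarily induced, and adds all edges between its two sides. We write $G^{(t)}$ for the result of $t$ rounds, and $\cl_k(G)$ for the graph at which the process stops. Our sketch recovers the input up to this closure.

\begin{theorem}\label{thm:sketch}
For every $k\in[n]$ there is a linear sketch of $\wt O(nk)$ bits from which one can recover, with high probability, bipartite subgraphs $H_1,\dots,H_{\lceil\log n\rceil}$ of the input $G$ such that $G\subseteq\bigcup_i\cl_k(H_i)$.
\end{theorem}

\paragraph{The classification.} We consider two classes of problems.

A \emph{query} is a function $P(G,\bar v)$ of a graph and a tuple of its vertices. It must be invariant under isomorphism and depend only on the components that meet $\bar v$. The tuple is revealed after the stream, and the algorithm has to output $P(G,\bar v)$. Any graph property or parameter, applied to the component of a given vertex, is a query. Let $\kappa_P(n)$ be the least $k\ge1$ such that, in $n$-vertex graphs, adding an edge between the sides of a $k$-solid bipartite subgraph never changes $P$.

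A \emph{spanning rule} $P$ is a relation ``$H$ spans $uv$''. It must hold when $uv\in H$, be preserved by adding edges to $H$, be invariant under isomorphism, and depend only on the components of $u$ and $v$. The algorithm has to output a subgraph of $G$ that spans every edge of $G$. The rule $d_H(u,v)\le t$ gives $t$-spanners. Let $\kappa_P(n)$ be the least $k\ge1$ such that every bipartite $n$-vertex graph $H$ spans all edges of $\cl_k(H)$.

A query is \emph{nontrivial} if adding some edge to some $n$-vertex graph changes it. A rule is nontrivial if some $n$-vertex graph fails to span some pair. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $c$ and $n_0$ such that the following holds for all $n\ge n_0$. Let $P$ be a nontrivial query or spanning rule, and let $\kappa=\kappa_P(n)$.
\begin{enumerate}
\item The sketch of Theorem~\ref{thm:sketch} with $k=\kappa$ solves $P$ on $n$ vertices using $\wt O(n\kappa)$ bits.
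\item Every algorithm that solves $P$ on $2n$ vertices, for streams of length at most $n^c$, uses at least $n^{1-\eps}\kappa$ bits.
\end{enumerate}
\end{theorem}

The constants do not depend on $P$, and the lower bound does not assume linearity. One can also use the theorem without knowing $\kappa$.

\begin{corollary}[Universality]\label{cor:univ}
For every $\eps>0$ and $S\ge n$, one linear sketch of $\wt O(Sn^{\eps})$ bits solves, on $n$ vertices and simultaneously, every query and spanning rule that has an $S$-bit algorithm on $2n$ vertices.
\end{corollary}

\begin{corollary}[Dichotomy]\label{cor:dich}
A query can be answered in $n^{1+o(1)}$ space if and only if, for some $k=n^{o(1)}$, its value never changes when an edge is added between the sides of a $k$-connected bipartite subgraph.
\end{corollary}

Table~\ref{tab:ex} illustrates the theorem. In each row, finding $\kappa$ takes a few lines (Section~\ref{sec:cor}).

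\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
\textbf{Problem} & $\boldsymbol\kappa$ & \textbf{Space, up to $n^{o(1)}$}\\\hline
$t$ edge disjoint $u$--$v$ paths & $\Theta(t)$ & $nt$\\\hline
$t$ internally disjoint $u$--$v$ paths & $\Theta(t)$ & $nt$\\\hline
Disjoint paths joining $t$ given pairs & $\Theta(t)$ & $nt$\\\hline
$t$-spanner & $n^{1+o(1)}/t$ & $n^2/t$\\\hline
\end{tabular}
\caption{Some instances of Theorem~\ref{thm:main}, for $t\le n/2$.}\label{tab:ex}
\end{table}

\paragraph{Scope.} Theorem~\ref{thm:sketch} applies to simple graphs as well, but the lower bound needs parallel edges. This is unavoidable, since on simple graphs \cite{FKN21} achieve stretch $\wt O(n^{2/3})$ in $\wt O(n)$ space. Their conjecture that this is optimal concerns simple graphs, and is not addressed here. Some restriction like our componentwise one is needed as well, since any property of graphs with $O(n)$ edges in total can be decided by sparse recovery. The theorem does not cover approximate estimation of parameters. Finally, it is a statement about space, and our decoder uses exhaustive search.

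\paragraph{Related work.} Classification theorems are known for frequency statistics \cite{BO10}, for norms \cite{AKR15}, and for the family of subgraph finding problems \cite{STTW26}. We know of none that covers general graph properties. Lower bounds that exploit deletions have addressed individual problems, such as spanning forests \cite{NY19}, spanners from Gaussian sketches \cite{AKY23}, and weighted spectral sparsifiers \cite{CKL22,CCY26}.

The closest work in technique is that of Chen, Chen and Yang \cite{CCY26}. They add a disjoint clique to make a general sketch local, and express a column of the sketch through small reserve sets of vertices. We use versions of both ideas. Their hard graph is a particular cycle of blocks, whereas we have to handle every solid graph. Splitting a stream into many random batches follows \cite{HLY19}.

The matrix behind our sketch is the bipartite rigidity, or matrix completion, matrix \cite{SC10,KNN16}. Vill\'anyi \cite{Vil25} proved that highly connected graphs are rigid. See \cite{Gar24} for other families of graph matroids and \cite{GJJV25} for the bipartite case. Our lower bound can be read as a theorem of this kind, with an arbitrary streaming algorithm in place of the matroid.

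\section{Preliminaries}\label{sec:prelim}
Logarithms are in base $2$, $\wt O$ hides polylogarithmic factors in $n$, and $n$ is sufficiently large. We identify a graph with its edge set. Random bits are not charged as space. For our sketch this makes no difference in the nonuniform setting: there are $2^{O(n^2\log n)}$ inputs, so Newman's sampling argument reduces the seed to $O(\log n)$ bits.

The operator $\cl_k$ is monotone and idempotent. Solid graphs are connected, so if $H\subseteq L\times R$ for disjoint $L,R$, then $\cl_k(H)\subseteq L\times R$. The next lemma is proved in Appendix~\ref{app}, by a vertex sampling argument in the spirit of \cite{CGK14}.

\begin{lemma}\label{lem:parts}
There is a constant $C$ with the following property. Let $Q$ be a $k$-solid bipartite graph with sides $U,V$ and at most $n$ vertices. Let $u_0\in U$, $v_0\in V$ and $1\le m\le k/(C\log n)$. Then there are disjoint sets $U_1,\dots,U_m\subseteq U\setminus\{u_0\}$ and $V_1,\dots,V_m\subseteq V\setminus\{v_0\}$ such that:
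\begin{itemize}
\item For all $i,j$, the graph $Q[U_i\cup V_j]$ is connected, and every vertex of $Q$ has a neighbor in it.
\item At least $k/2$ neighbors of $v_0$ other than $u_0$ lie in no $U_i$.
\end{itemize}
\end{lemma}

A \emph{signed sum} is a linear combination with coefficients in $\{0,\pm1\}$.

\begin{fact}\label{fact:ph}
Scan a list of vectors in $\Z^d$, where $d$ and the entries are bounded by $n^{O(1)}$. Select each vector that is not a signed sum of previously selected ones. Then $O(d\log n)$ vectors are selected.
\end{fact}
Indeed, the selected vectors have distinct subset sums. If there are $\ell$ of them, with entries at most $W$ in absolute value, then $2^\ell\le(2\ell W+1)^d$.

\section{Technical Overview}
\paragraph{The rigidity sketch (Section~\ref{sec:upper}).} Give each vertex $w$ a random vector $p_w$ of dimension $D=O(k\log n)$. Represent the edge $uv$ by the vector that holds $p_v$ at $u$ and $p_u$ at $v$. We show that a linear sketch can find a basis among the vectors of the input edges, in space nearly linear in the dimension $nD$.

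It remains to explain linear dependence combinatorially. We cut a dependence along $k$-separations until the graph that remains is solid. This shows that every pair in the span of $H$ lies in $\cl_k(H)$. If $D\ge kn^{\Omega(1)}$, then a constant number of completion rounds suffices. The lower bound for spanning rules relies on this stronger form.

\paragraph{Solid graphs hide edges (Section~\ref{sec:lower}).} We relabel a hard graph $G$ at random and give its edges large random multiplicities. An extra edge $e$ is invisible if its effect on the algorithm can be imitated by polynomially bounded changes to these multiplicities. After adding a disjoint clique, an algorithm with about $ns$ bits behaves like a system of about $s$ linear equations at each vertex. The coefficients are arbitrary functions of the labels. We need a solution supported on $G+e$, equal to $1$ on $e$, with polynomially bounded integer entries.

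Take the parts $U_i,V_j$ of Lemma~\ref{lem:parts}. If all vertices of a part had the same label, the equations would reduce to flow conservation in the connected graphs $Q[U_i\cup V_j]$. The solid graph would then be as good as a complete bipartite graph, where counting gives a solution.

The main step, Lemma~\ref{lem:untie}, passes from such tied labels to distinct random ones. It tracks how many extra vectors are still needed to generate a target set, and reduces this number by a factor $n^{\Omega(1)}$ in each phase. There are only constantly many phases, so the coefficients stay polynomial. We apply the lemma to each side of the graph in turn.

\section{The Rigidity Sketch}\label{sec:upper}
Fix disjoint vertex sets $L,R$ and a field $\F$. Throughout this section, pairs of vertices belong to $L\times R$. A \emph{configuration of dimension $D$} assigns to each vertex $w$ a vector $p_w$ with $D$ coordinates in an extension of $\F$. It is \emph{generic} if all coordinates are algebraically independent over $\F$.

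The vector $c_{uv}$ has one block per vertex. It holds $p_v$ in block $u$, $p_u$ in block $v$, and zero elsewhere. A \emph{stress} is a vector $\omega$ indexed by pairs with $\sum_f\omega_fc_f=0$. A pair $e$ is \emph{$D$-linked} in $H$ if $c_e$ lies in the span of $\{c_f:f\in H\}$ for a generic configuration. Each $c_{uv}$, and hence each vector $(y_w)_w$ in their span, satisfies
\begin{equation}\label{eq:equil}
\sum_{u\in L}p_u\otimes y_u=\sum_{v\in R}y_v\otimes p_v .
\end{equation}

\subsection{Linked pairs and completion}
The next two lemmas show that linkedness and completion agree up to logarithmic factors in the parameter. The first is a bipartite form of the rigid partition method of \cite{KLM23}.

\begin{lemma}\label{lem:tolinked}
Let $H\subseteq L\times R$ have at most $n$ vertices, and let $1\le m\le k/(C\log n)$. Then every edge of $\cl_k(H)$ is $m$-linked in $H$.
\end{lemma}
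\begin{proof}
By transitivity of span, it suffices to show that in a $k$-solid graph $Q$ with sides $U,V$, all of $U\times V$ is $m$-linked. Take the parts from Lemma~\ref{lem:parts}, and add the leftover vertices to $U_1$ and $V_1$. The graphs $Q[U_i\cup V_j]$ remain connected.

Let $p_w$ be the $i$th unit vector for $w\in U_i\cup V_i$. The vectors of the edges of $Q$ then form the direct sum of the incidence matrices of these $m^2$ connected bipartite graphs. Its rank is $m(|U|+|V|)-m^2$, and the generic rank is at least as large. The generic rank of $U\times V$ is at most this number, because \eqref{eq:equil} imposes $m^2$ independent conditions.
\end{proof}

\begin{lemma}\label{lem:structure}
Let $k\ge1$, $\rho\ge2$ and $h\ge0$ be integers. Set $D_0=8k\lceil\log(k^2+1)\rceil$, $\tau_0=0$ and $\tau_h=h\tau_{h-1}+1$. Suppose that $H\subseteq L\times R$ has at most $\rho^h+2$ vertices, and that $e$ is $D$-linked in $H$ for some $D\ge D_0+(2\rho+1)kh$. Then $e\in H^{(\tau_h)}$.
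\end{lemma}
\begin{proof}
We start with two operations on stresses of generic configurations.

\emph{Dropping a vertex.} This is the projection familiar from coning in rigidity theory. Let $z$ be a vertex. Replace every other vector on its side by its image modulo $p_z$, and delete the last coordinate on the opposite side. The result is a generic configuration of one dimension less. A stress, restricted to the pairs that avoid $z$, is a stress of the new configuration.

\begin{claim}\label{cl:split}
Let $\omega$ be a stress in dimension at least $D_0+k$, supported on $H'+e$, and let $(A,Z,B)$ be a $k$-separation of $H'$. Then $\omega=\omega'+\omega''$, where $\omega'$ is a stress on pairs inside $A\cup Z$ and $\omega''$ is a stress on pairs inside $B\cup Z$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:split}]
Let $Y$ be the set of pairs of $H'+e$ between $A$ and $B$. We first show that $\omega$ vanishes on $Y$. Drop $Z$. Tensor the equation at each $w\in A$ with $p_w$ as in \eqref{eq:equil}, and subtract the sum over $A\cap R$ from the sum over $A\cap L$. Pairs inside $A$ cancel, leaving $\sum_{uv\in Y}\pm\omega_{uv}\,p_u\otimes p_v=0$.

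It suffices to find one configuration in which these tensors are independent. Color the vertices randomly with $8k$ colors. An edge of $Y$ meets at most $2k$ others, and there are at most $k^2$ others in all. So it shares its ordered pair of colors with another edge with probability at most $\frac14+\frac1{64}<\frac12$. Hence there are $\lceil\log(k^2+1)\rceil$ colorings such that every edge has a unique pair of colors in one of them. Let $p_w$ concatenate the indicator vectors of the colors of $w$. Every tensor now has a nonzero coordinate at which all the others vanish, as required.

Return to the original configuration. Let $\omega^A$ be the restriction of $\omega$ to pairs that meet $A$. The vector $y=\sum_f\omega^A_fc_f$ vanishes outside $Z$. By \eqref{eq:equil}, the tensor $\sum_up_u\otimes y_u$ can be written as $\sum\eta_{uv}\,p_u\otimes p_v$, with $u\in Z\cap L$ and $v\in Z\cap R$. The vectors on each side of $Z$ are independent, so $y=\sum\eta_{uv}c_{uv}$. Take $\omega'=\omega^A-\eta$ and $\omega''=\omega-\omega'$.
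\end{proof}

We prove the lemma by induction on $h$, and may assume that $e\notin H$. On at most three vertices there is no nonzero stress, which settles $h=0$. For $h\ge1$, let $\tau=\tau_{h-1}$ and $H'=H^{(h\tau)}$.

We maintain a vertex set $W$ and a stress $\omega$ on $H'[W]+e$ with $\omega_e\ne0$. Initially $W$ is the whole vertex set and $\omega$ is supported on $H+e$. If $H'[W]$ is $k$-solid, then $e\in H^{(h\tau+1)}$ and we are done. Otherwise apply Claim~\ref{cl:split} to a $k$-separation $(A,Z,B)$ of $H'[W]$. Name the sides so that $\omega''_e\neq0$; in particular, $e$ avoids $A$. There are two cases.
\begin{itemize}
\item \emph{Heavy step: $|A|>\rho^{h-1}$.} Replace $\omega$ by $\omega''$ and drop the vertices of $Z\setminus e$. The new vertex set is $B\cup e$, and no new pair enters the support.
\item \emph{Light step: $|A|\le\rho^{h-1}$.} Replace $\omega$ by $\omega''$ and $W$ by $B\cup Z$. Pairs $f\subseteq Z$ with $\omega'_f\neq0$ may enter the support.
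\end{itemize}
Each step shrinks $W$, so the process ends. There are fewer than $\rho$ heavy steps, so the dimension stays at least $D-\rho k$. It remains to show that pairs entering in a light step belong to $H'$.

Define the \emph{level} of a light step as the least $\ell\ge1$ such that at most $\rho k$ vertices of $A$ lie in separators of earlier light steps of level at least $\ell$. Call these vertices \emph{marked}. Let $N_\ell$ count the light steps so far, including the current one, of level at least $\ell$. The sets $A$ of different steps are disjoint, so $\rho kN_{\ell+1}<kN_\ell$ whenever $N_{\ell+1}>0$. Since $N_1\le\rho^h$, all levels are at most $h$.

We show, by induction over the steps, that a pair $f$ entering at level $\ell$ lies in $H^{(\ell\tau)}$. In $\omega'$, drop $Z\setminus f$ and the marked vertices. We obtain a stress that is nonzero on $f$. It lives on at most $\rho^{h-1}+2$ vertices, in dimension at least $D-(2\rho+1)k$. Every other pair in its support lies in $\supp\,\omega\setminus\{e\}$ and has an unmarked endpoint in $A$. Such a pair is in $H$ or entered at a level below $\ell$, so it lies in $H^{((\ell-1)\tau)}$. The lemma for $h-1$ now gives $f\in H^{(\ell\tau)}\subseteq H'$.
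\end{proof}

\subsection{Recovering a basis}
The following lemma holds for any list of vectors. Like the sampling theory of matroids \cite{Kar98}, it rests on the fact that dense flats remain visible in a random sample.

\begin{lemma}\label{lem:basis}
Let $c_1,\dots,c_M\in\F^r$, where $\F$ is finite and $|\F|\ge M$. There is a random linear map from $\F^M$ to $\F^{O(r\log^5M)}$ such that, for every $x$, with probability $1-O(1/M)$ one can compute from the image of $x$ a set $H\subseteq\supp\,x$ whose vectors span $\{c_e:e\in\supp\,x\}$.
\end{lemma}
\begin{proof}
A \emph{flat over} a subspace $\Psi$ is a subspace $\Phi$ spanned by $\Psi$ and some of the $c_e$. There are at most $M^d$ flats with $\dim(\Phi/\Psi)=d$. A set of indices is \emph{$\lambda$-sparse over $\Psi$} if, for every flat $\Phi$, at most $\lambda\dim(\Phi/\Psi)$ of its members have $c_e\in\Phi\setminus\Psi$. Let $\mu$ be a sufficiently large integer of order $\log^3M$.

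\emph{Decoding a sparse vector.} Store $\sum_e\xi_{je}x_ec_e$ for $j\le8\mu+3$, with independent uniform $\xi_{je}\in\F$. Fix $\Psi$, work modulo $\Psi$, and ignore indices with $c_e\in\Psi$. A nonzero $z$ whose support spans $d$ dimensions is mapped to zero with probability $|\F|^{-(8\mu+3)d}$. At most $(M|\F|)^{4\mu d}\le|\F|^{8\mu d}$ such vectors have $4\mu$-sparse support. So with probability $1-O(M^{-3})$ none of them is mapped to zero. In that case, if $\supp\,x$ is $2\mu$-sparse over $\Psi$, the sketch determines all $x_e$ with $c_e\notin\Psi$.

\emph{Halving the sparsity.} We maintain $H\subseteq\supp\,x$, with span $\Psi$, such that $\supp\,x$ is $\lambda$-sparse over $\Psi$. Initially $H=\emptyset$ and $\lambda=M$. Once $\lambda\le\mu$, we decode everything outside $\Psi$ and finish. Until then we halve $\lambda$ as follows, using fresh sketches for each value of $\lambda$.

Let $\ell=\lceil\log M\rceil+2$ and $\gamma=1/(100\ell)$. Take $\ell$ independent samples of the coordinates of $x$ at rate $\mu/\lambda$. By Chernoff and union bounds, all are $2\mu$-sparse over $\Psi$, so we can decode them outside $\Psi$. For a set $X$ of vectors, let $N(X)$ count the $e\in\supp\,x$ with $c_e\in X$. Let $N_i(X)$ be the same count in the $i$th sample, multiplied by $\lambda/\mu$.

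Set $\Psi_0=\Psi$ and $\theta_i=\frac\lambda8(1+\frac i\ell)$. For $i=1,\dots,\ell$, choose a flat $\Psi_i$ over $\Psi_{i-1}$ that maximizes
\[N_i(\Psi_i\setminus\Psi_{i-1})-\theta_id_i,\qquad\text{where } d_i=\dim(\Psi_i/\Psi_{i-1}).\]
A maximizer is spanned over $\Psi_{i-1}$ by sampled elements, and we add these to $H$. The $i$th sample is independent of $\Psi_{i-1}$. Hence, with probability $1-O(M^{-3})$, all flats $\Phi'\subseteq\Phi$ over $\Psi_{i-1}$ satisfy
\begin{equation}\label{eq:conc}
|N_i(\Phi\setminus\Phi')-N(\Phi\setminus\Phi')|\le\gamma\bigl(N(\Phi\setminus\Phi')+\lambda\dim(\Phi/\Psi_{i-1})\bigr).
\end{equation}
Indeed, for $\dim(\Phi/\Psi_{i-1})=d$ there are at most $(d+1)M^{2d}$ pairs, and each fails with probability at most $2e^{-\gamma^2\mu d/3}$.

Let $\Phi$ be a flat over $\Psi_i$ with $\dim(\Phi/\Psi_i)=d$. Maximality gives $N_i(\Phi\setminus\Psi_i)\le\theta_id$. By \eqref{eq:conc},
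\begin{equation}\label{eq:next}
N(\Phi\setminus\Psi_i)\le\theta_id+2\gamma\lambda(d+d_i).
\end{equation}
Take $\Phi=\Psi_{i+1}$, and use \eqref{eq:conc} for sample $i+1$. We get
\[\theta_{i+1}d_{i+1}\le N_{i+1}(\Psi_{i+1}\setminus\Psi_i)\le\theta_id_{i+1}+4\gamma\lambda(d_i+d_{i+1}).\]
Since $\theta_{i+1}-\theta_i>12\gamma\lambda$, this implies $d_{i+1}\le d_i/2$. As $d_1\le M$, we have $d_\ell=0$. By \eqref{eq:next}, $\supp\,x$ is then $\lambda/2$-sparse over $\Psi_\ell$. In total we use $O(\log^2M)$ sketches, each of dimension $O(\mu r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
Identify the vertices with distinct strings of $\lceil\log n\rceil$ bits. Let $G_i$ consist of the edges whose endpoints differ in bit $i$. These bipartite graphs cover $G$. Let $\F$ be a prime field of polynomial size, larger than $n^{10}$ and than the stream length. Reducing the multiplicities into $\F$ preserves their support.

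Let $D=O(k\log n)$ be the bound of Lemma~\ref{lem:structure} for $\rho=2$ and $h=\lceil\log n\rceil$. Choose each $p_w\in\F^D$ uniformly. By the Schwartz--Zippel lemma, with high probability the vectors of $G_i$ have their generic rank. Lemma~\ref{lem:basis}, with $r=nD$ and the list padded to $M=n^2$, finds $H_i\subseteq G_i$ of the same rank using $\wt O(nk)$ bits. The generic rank of $H_i$ is at least this rank, so it equals the generic rank of $G_i$. Thus every edge of $G_i$ is $D$-linked in $H_i$, and Lemma~\ref{lem:structure} gives $G_i\subseteq\cl_k(H_i)$.
\end{proof}

\section{Solid Graphs Hide Edges}\label{sec:lower}
In this section we show that a small algorithm cannot detect an edge created by a bounded number of completion rounds.

\begin{theorem}\label{thm:hide}
For every $\eps>0$ and $t\ge1$ there is $c$ such that the following holds for large $n$. Let $G$ have $n$ vertices, and let $e\notin G$. Assume that either $S\le n^{1-\eps}$, or $S\le n^{1-\eps}k$ and $t$ rounds of $k$-completion add $e$ to $G$. Let $\pi$ be a uniformly random labeling of $G\sqcup K_n$ by $[2n]$.

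Then there are two random streams of length at most $n^c$, with input graphs $\pi(G\sqcup K_n)$ and $\pi((G+e)\sqcup K_n)$, that no $S$-bit algorithm distinguishes with advantage $0.1$. This holds even if the algorithm is given $\pi$ after the stream.
\end{theorem}

Set $\delta=\eps/5$ and $r=\lceil20/\delta\rceil$. In this section, \emph{polynomial} means at most $n^{O(1)}$, and all implied constants depend only on $\eps$ and $t$. A vector is \emph{generated} by a set if it is an integer combination of its members whose coefficients have polynomial $\ell_1$ norm. Each use of transitivity increases the exponent, and we will nest only a constant number of such uses.

\subsection{From tied labels to distinct labels}
The next lemma concerns \emph{positions} $p$, each of which contributes a set of vectors $A_i(p,z)$ when it carries the label $z$. The hypothesis says that one part suffices if all its positions may use the same few reference labels. The conclusion says that all parts together suffice when every position uses only its own random label.

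\begin{lemma}\label{lem:untie}
Let $P_1,\dots,P_m$ be disjoint sets of positions, with $m\ge r\Delta n^\delta$. Draw a label $\pi(p)$ for every position, and sets $Z_0,\dots,Z_{r-1}$ of $\Delta$ labels each, all uniformly without replacement from a set of at most $n$ labels.

For $0\le i\le r$, let $B_i\subseteq\Z^d$ be a set of vectors with polynomial entries, where $d\le n^2$, and let $A_i(p,z)\subseteq B_i$. These sets may depend on $Z_0,\dots,Z_{i-1}$, but on no other random choice. Let $\mathcal E_i$ be the event that, for every $j$, the set $B_{i+1}$ is generated by $\bigcup_{p\in P_j,\,z\in Z_i}A_i(p,z)$.

Then, except with probability $n^{-8}$, either some $\mathcal E_i$ fails or $B_r$ is generated by $\bigcup_{i,p}A_i(p,\pi(p))$.
\end{lemma}
\begin{proof}
Divide the parts into batches $0,\dots,r-1$ of at least $\Delta n^\delta/2$ parts each. Let $\cC_i$ be the union of the sets $A_{i'}(p,\pi(p))$ over $i'<i$ and $p$ in batch $i'$. We construct sets $F_i$ such that $B_i$ is generated by $\cC_i\cup F_i$ whenever $\mathcal E_0,\dots,\mathcal E_{i-1}$ hold. The set $F_i$ will depend only on the batches and reference sets of index below $i$. Let $F_0$ be the standard basis. Once an event fails, let all later $F_i$ be empty.

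Given $F_i$, fix a representation of each $b\in B_i$, and let $\varphi(b)\in\Z^{F_i}$ be its coefficients on $F_i$. Go through the positions $p$ of batch $i$ in a fixed order, and scan the vectors $\varphi(b)$, $b\in A_i(p,\pi(p))$, as in Fact~\ref{fact:ph}. For any label $z$, let $F(p,z)\subseteq A_i(p,z)$ be the set that would be selected at $p$ if its label were $z$, with the earlier positions unchanged.

Take any $b\in A_i(p,z)$. Subtracting a signed sum of members of $F(p,z)$ and of vectors selected before $p$ cancels its coefficients on $F_i$. Hence $A_i(p,z)$ is generated by $\cC_{i+1}\cup F(p,z)$. By $\mathcal E_i$, we may therefore take
\[F_{i+1}=\bigcup_{p\in P_j,\,z\in Z_i}F(p,z)\]
for any part $P_j$ of the batch. Choose the part for which this set is smallest. Its size is polynomial by Fact~\ref{fact:ph}.

Condition on $Z_0,\dots,Z_{i-1}$ and on the labels of all positions before $p$. This determines $F(p,\cdot)$. Both $\pi(p)$ and a random member of $Z_i$ are now uniform among the unexposed labels. Therefore
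\[\E\sum_p\sum_{z\in Z_i}|F(p,z)|=\Delta\cdot\E\sum_p|F(p,\pi(p))|=O(\Delta\log n)\cdot\E|F_i|,\]
where $p$ ranges over the batch. Dividing by the number of parts gives $\E|F_{i+1}|\le n^{-\delta/2}\,\E|F_i|$. Thus $\E|F_r|\le n^{2-10}$, and $F_r$ is empty except with probability $n^{-8}$.
\end{proof}

\subsection{Local systems}
A \emph{local system of width $s$} consists of a graph $\cG$ on a set $\Omega$ of $n$ labels, and vectors $a(x,z),a(z,x)\in\{0,\pm1\}^s$ for each $xz\in\cG$. Let $\hat c_{xz}\in(\Z^s)^\Omega$ hold $a(x,z)$ in block $x$, $a(z,x)$ in block $z$, and zero elsewhere. No relation between the vectors of different pairs is assumed.

\begin{lemma}\label{lem:local}
Let $s\ge1$ and $sn^{2\delta}\le k\le n$. Every local system of width $s$ has a subgraph $\cG'\subseteq\cG$, with $|\cG\setminus\cG'|=O(n^2/\log n)$, for which the following holds. Let $Q$ be a $k$-solid bipartite graph with sides $U,V$, let $e\in U\times V$, and let $\pi$ be a uniformly random injection of $U\cup V$ into $\Omega$. Then, except with probability $n^{-4}$, either $\pi(e)\notin\cG'$ or $\hat c_{\pi(e)}$ is generated by $\{\hat c_f:f\in\pi(Q)\cap\cG\}$.
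\end{lemma}
It is important that $\cG'$ does not depend on $Q$. This will allow us to iterate the lemma.

\begin{proof}
\textbf{Reference systems.} Let $s_i=s\lceil\log n\rceil^{2i}$. A \emph{reference system} consists of disjoint sets of labels: the sets $X_{i,0},\dots,X_{i,r-1},X_i,Z_i$ of size $s_{i+1}$ for each $0\le i<r$, and one more set $X_r$ of size $s_{r+1}$. It uses $\wt O(s)$ labels in total.

A reference system defines decreasing sets $\cG_i$ of ordered pairs, with vectors $b_i(x,z)\in\{0,\pm1\}^{s_i}$ for $(x,z)\in\cG_i$. Let $\cG_0$ contain both orientations of each edge of $\cG$, and let $b_0(x,z)=a(z,x)$. Call $\omega\in\Z^\Omega$ \emph{$(i,z)$-balanced} if it is supported on $\{x:(x,z)\in\cG_i\}$ and $\sum_x\omega_xb_i(x,z)=0$. We pass from $i$ to $i+1$ in two stages.
\begin{enumerate}
\item Set $\cG_{i,0}=\cG_i$. For $l<r$, keep $(x,z)\in\cG_{i,l}$ in $\cG_{i,l+1}$ if $b_i(x,z)$ is a signed sum of the vectors $b_i(x',z)$ with $x'\in X_{i,l}$ and $(x',z)\in\cG_{i,l}$.
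\item Keep $(x,z)\in\cG_{i,r}$ in $\cG_{i+1}$ if $x\notin X_i$, $z\notin Z_i$, and there is a $\{0,\pm1\}$-matrix $\Gamma_{xz}$ as follows. It is supported on the pairs of $\cG_{i,r}$ in $(X_i+x)\times(Z_i+z)$, and its $(x,z)$ entry is $1$. Each column $z'$ is $(i,z')$-balanced. Each row $x'$ satisfies $\sum_{z'}\Gamma_{xz}(x',z')\,a(x',z')=0$. Fix such a matrix, and let $b_{i+1}(x,z)$ be its column $z$ restricted to $X_i$.
\end{enumerate}
The system \emph{serves} $(x,z)$ if some $(r,z)$-balanced $\{0,\pm1\}$-vector supported on $X_r+x$ has entry $1$ at $x$.

Draw $x$, $z$ and a reference system uniformly without replacement. In a step of the first stage, condition on $z$ and on the earlier sets. The labels in $X_{i,l}+x$ are exchangeable. By Fact~\ref{fact:ph}, the step discards $(x,z)$ with probability $O(s_i\log n/s_{i+1})=O(1/\log n)$. The same argument applies to the final requirement of being served.

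In the second stage, the rows $X_i+x$ are exchangeable, and so are the columns $Z_i+z$. There are $(s_{i+1}+1)^2$ entries and only $(s_{i+1}+1)(s+s_i)$ equations. So Fact~\ref{fact:ph} again bounds the probability of discarding $(x,z)$ by $O(1/\log n)$.

There are constantly many steps. Let $\cG'$ contain the edges $xz\in\cG$ for which each orientation is served, with probability at least $1/2$, by a random reference system avoiding $x$ and $z$. By Markov's inequality, $|\cG\setminus\cG'|=O(n^2/\log n)$.

\medskip\noindent\textbf{Loads.} For an $(i,z)$-balanced $\omega$, let $\load(\omega,z)$ hold $\omega_xa(x,z)$ in each block $x$. Suppose that $\omega$ is $(i+1,z)$-balanced, and put $\Gamma=\sum_x\omega_x\Gamma_{xz}$. By the definition of $b_{i+1}$, column $z$ of $\Gamma$ vanishes on $X_i$, so it equals $\omega$. In particular, $\omega$ is also $(i,z)$-balanced. The row equations give
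\begin{equation}\label{eq:ref}
\load(\omega,z)=-\sum_{z'\in Z_i}\load(\Gamma(\cdot,z'),z').
\end{equation}
Here $\Gamma(\cdot,z')$ is $(i,z')$-balanced, uses only pairs of $\cG_{i,r}$, is supported on $\supp\,\omega\cup X_i$, and has $\ell_1$ norm at most $n\|\omega\|_1$. Moreover, every $(i,z)$-balanced vector is $(0,z)$-balanced, and hence
\begin{equation}\label{eq:load}
\load(\omega,z)=\sum_x\omega_x\hat c_{xz}.
\end{equation}

\noindent\textbf{One reference system.} Write $e=u_0v_0$, and apply Lemma~\ref{lem:parts} with $m=\lfloor k/(C\log n)\rfloor\ge rs_rn^\delta$. Call the neighbors of $v_0$ in its second item the \emph{pool}. Reserve distinct pool vertices for the elements of a reference system, so that their labels under $\pi$ form a random system. Let $U'$ be $U$ without the vertices reserved for the sets $Z_i$. Let $N(\cdot)$ denote neighborhoods in $Q[U'\cup V]$.

\begin{claim}\label{cl:inner}
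Fix $i<r$, $z\in\Omega$ and $j\le m$. Except with probability $n^{-8}$, the following holds. Every $(i,z)$-balanced $\omega$ supported on $\{x\in\pi(U'):(x,z)\in\cG_{i,r}\}$ can be written as $\sum_{v\in V_j}\omega^v$, where $\omega^v$ is $(i,z)$-balanced, is supported on $\pi(N(v))$, and satisfies $\|\omega^v\|_1\le n^{O(1)}\|\omega\|_1$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:inner}]
Condition on the reference sets with first index below $i$. Apply Lemma~\ref{lem:untie} with parts $U_1,\dots,U_m$, reference sets $X_{i,0},\dots,X_{i,r-1}$, and
\[B_l=\bigl\{b_i(x,z)\otimes(1_v-1_{v'}):(x,z)\in\cG_{i,l},\ v,v'\in V_j\bigr\}.\]
Let $A_l(u,x)$ consist of these vectors for the given $x$ and for $v,v'\in N(u)$. It is empty if $(x,z)\notin\cG_{i,l}$. The events $\mathcal E_l$ always hold. Indeed, the first stage expresses $b_i(x,z)$ through $X_{i,l}$, and $1_v-1_{v'}$ telescopes along a path in any of the connected graphs $Q[U_{j'}\cup V_j]$. So we may assume that $B_r$ is generated by the sets $A_l(u,\pi(u))$.

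Given $\omega$, first place each entry $\omega_{\pi(u)}$ in $\omega^{v(u)}$, for some neighbor $v(u)\in V_j$ of $u$. Fix $v^*\in V_j$. Since $\omega$ is balanced, the imbalances of the vectors $\omega^v$ together form the vector
\[\sum_u\omega_{\pi(u)}\,b_i(\pi(u),z)\otimes(1_{v(u)}-1_{v^*}).\]
This is a combination of members of $B_r$, and hence of members of the sets $A_l(u,\pi(u))$, with total weight $n^{O(1)}\|\omega\|_1$. A member of $A_l(u,\pi(u))$ is the effect of moving one unit of the entry of $u$ between two of its neighbors. Making the opposite moves balances every $\omega^v$ and preserves their sum.
\end{proof}

\begin{claim}\label{cl:outer}
Except with probability $O(n^{-6})$, if the system serves $(\pi(u_0),\pi(v_0))$, then $\hat c_{\pi(e)}$ is generated by $\{\hat c_f:f\in\pi(Q)\cap\cG\}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:outer}]
Condition on the labels of $U'$. Apply Lemma~\ref{lem:untie} with parts $V_1,\dots,V_m$ and reference sets $Z_0,\dots,Z_{r-1}$. Let $B_i$ consist of the vectors $\load(\omega,z)$, where $z\in\Omega$ and $\omega$ is $(i,z)$-balanced, supported on $\pi(U')$, and of $\ell_1$ norm at most $W_i$. Let $A_i(v,z)$ consist of these vectors for the given $z$ and for $\omega$ supported on $\pi(N(v))$. Here $W_r=n$, and $W_i/W_{i+1}$ is $n$ times the polynomial factor in Claim~\ref{cl:inner}. These sets depend only on $Z_0,\dots,Z_{i-1}$.

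Except with probability $rn^{-6}$, the conclusion of Claim~\ref{cl:inner} holds for all $i,z,j$. Then every $\mathcal E_i$ holds: apply \eqref{eq:ref}, and split each $\Gamma(\cdot,z')$ along $V_j$. So we may assume that $B_r$ is generated by the sets $A_i(v,\pi(v))$. By \eqref{eq:load}, it is then generated by the edges of $\pi(Q)\cap\cG$.

Let $\omega$ be the vector that serves the pair. Its load belongs to $B_r$. By \eqref{eq:load}, this load is $\hat c_{\pi(e)}$ plus a signed sum of vectors $\hat c_{x\pi(v_0)}$ with $x\in X_r$. These come from edges of $\pi(Q)\cap\cG$, because pool vertices are adjacent to $v_0$.
\end{proof}

\noindent\textbf{Many reference systems.} Generate $\pi$ as follows. Choose the labels $x,z$ of $u_0,v_0$. Draw $\lceil5\log n\rceil$ independent reference systems avoiding them, each listed in random order. Give the distinct labels that occur, in order of first appearance, to the first vertices of the pool. There is room, as $\wt O(s)\le k/2$. Complete $\pi$ uniformly.

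Condition on which entries of the lists are equal. By symmetry $\pi$ is still uniform, and each system now occupies fixed pool vertices. So Claim~\ref{cl:outer} applies to each system. On the other hand, for any $xz\in\cG'$, the probability that none of the independent systems serves $(x,z)$ is at most $n^{-5}$. A union bound proves the lemma.
\end{proof}

\subsection{From algorithms to local systems}
Let $M=\binom{2n}2$, and let $T$ and $W$ be polynomial parameters to be fixed below. Both streams start with $T$ batches of insertions. Batch $j$ inserts an independent uniform vector $y_j\in\{0,\dots,M-1\}^M$. A last batch moves each multiplicity directly to its final value. The final vector $x^0$ of the first stream has independent uniform entries in $[W]$ on $\pi(G\sqcup K_n)$, and zeros elsewhere. The second stream ends at $x^1=x^0+1_{\pi(e)}$.

Fix the coins that the algorithm uses in each batch. Let $\sigma$ be the sequence of its states after the first $T$ batches, and let $Y=\sum_jy_j$. Note that $(\sigma,Y)$ is independent of $(\pi,x^0)$. The final state in stream $b$ is a function of $\sigma$ and $x^b-Y$. For $v\in\Z^M$, let $\|v\|_\sigma$ be the total variation distance between $Y$ and $Y+v$, conditioned on $\sigma$. This function is symmetric and subadditive.

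\begin{lemma}\label{lem:period}
For every $\eta=n^{-O(1)}$ there is a polynomial $T$ such that the following holds with probability $0.99$ over $\sigma$. In every set $J$ of pairs, all but $S+12$ pairs $f$ satisfy $\|1_f-g\|_\sigma\le\eta$ for some signed sum $g$ of the vectors $1_{f'}$, $f'\in J\setminus\{f\}$.
\end{lemma}
\begin{proof}
Given $\sigma$, the vectors $y_j$ are independent, and each is uniform on a set $\mathcal A_j$. There are $2^S$ possible states after a batch, so $\mathcal A_j$ has density below $2^{-S}/1000$ with probability at most $1/1000$. With probability $0.99$, this happens for at most $T/10$ indices. Fix such a $\sigma$.

By independence, $\sum_jI(y_j;Y)\le H(Y)\le M\log(TM)$. So some $j$ with dense $\mathcal A_j$ has $I(y_j;Y)\le2M\log(TM)/T$. Put $Y'=Y-y_j$. For a large polynomial $T$, Pinsker's and Markov's inequalities show that $Y'+y$ is within distance $\eta/2$ of $Y$ for at least half of the $y\in\mathcal A_j$. Call this half $\mathcal A$. For $y,y'\in\mathcal A$, the variables $Y'+y$ and $Y'+y'$ are within distance $\eta$. Adding an independent $y_j$ to both gives $\|y-y'\|_\sigma\le\eta$.

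All translates of $\mathcal A$ by $0/1$ vectors lie in a box of size $(M+1)^M<3M^M$. So among any $2^{S+13}$ such translates, two intersect. It follows that any $S+13$ pairs have a nontrivial signed sum of norm at most $\eta$. Take a maximal subset of $J$ with no such sum. Every pair outside it has the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hide}]
Fix $\sigma$ as in Lemma~\ref{lem:period}. Let $q=\lfloor Sn^{\eps/2-1}\rfloor$, which is at most $n^{1-\eps/2}$. Let $J$ consist of $\lfloor n/(2q+2)\rfloor$ disjoint copies of $K_{q+1,q+1}$. It has at least $n(q+1)/4$ edges, so $S+12=o(|J|)$. Fix an edge $ww'$ of $J$, and embed $J-w-w'$ in the clique $K_n$.

Expose the labels of the clique, and let $\Omega$ be the remaining $n$ labels. Any ordered pair $(x,z)$ of distinct labels in $\Omega$ completes a copy of $J$, by playing the role of $(w,w')$. Put $xz$ in $\cG$ if, for one of its orientations, it satisfies the conclusion of Lemma~\ref{lem:period} in this copy. The graph $J$ is edge transitive. Over the labels of the clique and a random $(x,z)$, the pair $xz$ is therefore a uniform edge of a uniform copy of $J$. Hence $\cG$ misses $o(n^2)$ pairs in expectation.

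Let $I$ be the set of labels of the $2q$ other neighbors of $w$ and $w'$. For $xz\in\cG$, fix the signed sum provided by the lemma. Let $a(x,z)\in\{0,\pm1\}^I$ list its coefficients on the pairs $xi$, $i\in I$, and define $a(z,x)$ likewise. This is a local system of width $s=2q$. Let $\Lambda$ be the linear map that sends coordinate $i$ of block $x$ to $1_{xi}$. Then every $f\in\cG$ satisfies
\begin{equation}\label{eq:local}
\|1_f-\Lambda\hat c_f-g_f\|_\sigma\le\eta,
\end{equation}
where $g_f$ is a signed sum of edges of the clique.

We claim that, with probability $1-o(1)$, we have $\pi(e)\in\cG$ and
\begin{equation}\label{eq:rep}
\hat c_{\pi(e)}=\sum_{f\in\pi(G)\cap\cG}\omega_f\hat c_f,\qquad\omega\text{ integral},\quad\|\omega\|_1<W^*,
\end{equation}
for a polynomial $W^*$ that does not depend on $\eta$, $T$ or $W$. If $q=0$, which covers the case $S\le n^{1-\eps}$, take $\omega=0$.

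Otherwise $k\ge sn^{2\delta}$. Let $\cG^0=\cG$, and let $\cG^{j+1}$ be the subgraph that Lemma~\ref{lem:local} provides for the system restricted to $\cG^j$. Each edge of $G^{(j+1)}\setminus G^{(j)}$ joins the sides of a $k$-solid bipartite subgraph of $G^{(j)}$. Apply the lemma to this subgraph. All these applications succeed except with probability $n^{-2}$. By induction on $j\le t$, the vector of every pair in $\pi(G^{(j)})\cap\cG^j$ is then generated by the edges of $\pi(G)\cap\cG$. Since $\cG^t$ misses $o(n^2)$ pairs in expectation, the claim follows.

Combine \eqref{eq:local} and \eqref{eq:rep}. The terms involving $\Lambda$ cancel, and we get $\|1_{\pi(e)}-v\|_\sigma\le(W^*+1)\eta$ for
\[v=g_{\pi(e)}+\sum_f\omega_f(1_f-g_f).\]
The vector $v$ is supported on $\pi(G\sqcup K_n)$, and $\|v\|_1\le M(W^*+1)$. Set $\eta=1/(100(W^*+1))$ and $W=100M(W^*+1)$. Then $x^1-Y$ is within distance $0.01$ of $x^0+v-Y$. The latter is within distance $\|v\|_1/W\le0.01$ of $x^0-Y$. The total advantage is thus at most $0.03+o(1)$. Both streams have polynomial length, and their distributions do not depend on the algorithm.
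\end{proof}

\section{The Sketch is Universal}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Upper bound.} Let $H=\bigcup_iH_i$ be the output of Theorem~\ref{thm:sketch} for $k=\kappa$. For a spanning rule, each edge of $G$ is spanned by some $H_i$, and hence by $H$. For a query, $H\subseteq G\subseteq\cl_k(H)$ implies $\cl_k(G)=\cl_k(H)$. Passing to the closure one edge at a time does not change $P$. So $P(G,\bar v)=P(H,\bar v)$ for all $\bar v$.

\medskip\noindent\textbf{Lower bound.} Let $S\le n^{1-\eps}\kappa$. Call $(G,e)$ \emph{critical} if adding $e$ changes the query at some $\bar v$ or, for a spanning rule, if $G$ does not span $e$. Adding a disjoint clique preserves this. A correct algorithm distinguishes the two inputs of Theorem~\ref{thm:hide} for a critical pair with advantage $1/3$. For a query, ask about $\pi(\bar v)$. For a spanning rule, check whether the output contains $\pi(e)$. It therefore suffices to find a critical pair to which Theorem~\ref{thm:hide} applies with $\eps/2$ in place of $\eps$.

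If $\kappa\le n^{\eps/2}$, then $S\le n^{1-\eps/2}$, and any critical pair will do. Assume that $\kappa>n^{\eps/2}$. For a query, the minimality of $\kappa$ gives a critical pair in which $e$ is added by one round of $(\kappa-1)$-completion, and $S\le n^{1-\eps/2}(\kappa-1)$.

For a spanning rule, minimality gives a critical pair with $G$ bipartite and $e\in\cl_{\kappa-1}(G)$. By Lemma~\ref{lem:tolinked}, $e$ is $\Omega(\kappa/\log n)$-linked in $G$. Set $k=\lceil\kappa n^{-\eps/2}\rceil$, $\rho=\lceil n^{\eps/4}\rceil$ and $h=\lceil4/\eps\rceil$. Lemma~\ref{lem:structure} requires only dimension $O(\kappa n^{-\eps/4})$. So $e$ is added by $\tau_h$ rounds of $k$-completion. The number $\tau_h$ depends only on $\eps$, and $S\le n^{1-\eps/2}k$.
\end{proof}

\subsection{Corollaries}\label{sec:cor}
If a nontrivial problem has an $S$-bit algorithm, then $\kappa\le Sn^{\eps-1}$. The output of the sketch with $k=\min\{n,\lceil Sn^{\eps-1}\rceil\}$ is valid for all such problems, since a $k$-solid graph is $k'$-solid for every $k'\le k$. This proves Corollary~\ref{cor:univ}. Corollary~\ref{cor:dich} follows because solidity and vertex connectivity are polynomially related.

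We now verify Table~\ref{tab:ex}. Consider two or more layers of size $a\ge10$, with consecutive layers completely joined, and with at most one edge removed. This graph is $k$-solid for $k=\lfloor a/10\rfloor$. Indeed, in a $k$-separation, each vertex outside $Z$ is on the same side as all but $2k+1$ vertices of each adjacent layer. This forces all vertices outside $Z$ onto one side.

\paragraph{Disjoint paths.} Adding the missing edge to $K_{t,t}-uv$ changes each of the first three queries. For the third, take as terminal pairs a perfect matching that contains $uv$. Hence $\kappa=\Omega(t)$.

For the first two queries, $\kappa=O(t)$ by Menger's theorem, since fewer than $t$ vertices and edges cannot separate two vertices of a $t$-connected subgraph. For the third, we use the theorem of Thomas and Wollan \cite{TW05}: in a $10t$-connected graph, any $t$ disjoint pairs can be joined by disjoint paths. Suppose that $e$ has both ends in a $10t$-connected subgraph $Q$, and that $G+e$ has the required paths. Reroute each path that meets $Q$ between its first and last vertex in $Q$. If $j$ of the paths meet $Q$ in a single vertex, delete these vertices first, which leaves a $10(t-j)$-connected graph. The new paths avoid $e$, so $\kappa=O(t)$.

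\paragraph{Spanners.} Take $t+2$ or $t+3$ layers, whichever is even, of size $\lfloor n/(t+3)\rfloor$. The end layers lie on opposite sides, at distance more than $t$. Hence $\kappa=\Omega(n/t)$. Conversely, cover all pairs by $\wt O(n^2/t^2)$ sets of $t+1$ vertices, as in \cite{FKN21}, and compute a spanning forest of each set by \cite{AGM12}. This gives a $t$-spanner in $\wt O(n^2/t)$ space. So $\kappa\le n^{1+o(1)}/t$ by Theorem~\ref{thm:main}.

\begin{remark}
For spanning rules, Theorem~\ref{thm:main} also holds for simple graphs whose edges are \emph{toggled} by the stream, and hence for sketches over $\F_2$. For the upper bound, use a field of characteristic $2$. For the lower bound, take each $y_j$ uniform in $\F_2^M$, let $x^0$ be a uniform subset of $\pi(G\sqcup K_n)$, and reduce \eqref{eq:rep} modulo $2$. By monotonicity, this subset does not span $\pi(e)$.
\end{remark}

\appendix
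\section{Omitted Proof from Section~\ref{sec:prelim}}\label{app}
\begin{proof}[Proof of Lemma~\ref{lem:parts}]
A \emph{small sample} keeps each vertex independently with probability $1/k$. We first show that, with probability $1-n^{-5}$, the union of $O(\log n)$ independent small samples is connected and contains a neighbor of every vertex.

All degrees exceed $k$, so the first $O(\log n)$ samples give a set $X$ that contains a neighbor of every vertex. From then on, adding vertices creates no new components. Suppose that $Q[X]$ is disconnected, and fix a component $K$. Let $Z_1$ be the set of vertices with neighbors in both $K$ and $X\setminus K$. Let $A$ be the set of remaining vertices with a neighbor in $K$, and let $B$ be the rest. Let $Z_2$ be the set of vertices in $A\cup B$ with more than $k$ neighbors on the opposite side. Note that $K\subseteq A\setminus Z_2$ and $X\setminus K\subseteq B\setminus Z_2$. We claim that two fresh small samples join $K$ to another component with probability at least $1/4$.

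Suppose that $|Z_1\cup Z_2|>k$. The first sample hits this set with probability at least $1-1/e$. A vertex of $Z_1$ suffices. For a vertex of $Z_2$, the second sample contains one of its opposite neighbors with probability at least $1-1/e$, and this also suffices.

Otherwise, since $Q$ is $k$-solid, more than $k^2$ edges join $A\setminus Z_2$ to $B\setminus Z_2$. They have maximum degree at most $k$. Fix $k^2$ of them, and let $\xi$ count those with both ends in the first sample. Then $\E\xi=1$ and $\E\xi^2\le1+k^2\cdot2k/k^3+1=4$. So $\xi>0$ with probability at least $1/4$, which proves the claim.

Consequently, each pair of samples multiplies the expected number of components, minus one, by at most $7/8$. So $O(\log n)$ pairs suffice. Both properties are preserved by adding vertices. They therefore hold, with probability $1-n^{-5}$, for a sample of any rate at least $C\log n/(2k)$, where $C$ is a large constant.

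Now give each vertex, independently, each of the colors $1,\dots,m$ with probability $1/(2m)$, and no color with probability $1/2$. Let $U_i$ and $V_i$ be the color classes. Each $U_i\cup V_j$ is a sample of rate $1/(2m)$, so the first item fails with probability at most $n^{-3}$. With probability at least $1/8$, both $u_0$ and $v_0$ are uncolored, and so are at least half of the other neighbors of $v_0$. There are at least $k$ such neighbors, so a suitable coloring exists.
\end{proof}
\end{document}
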